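\documentclass[12pt]{amsart}
\usepackage[top=80pt,bottom=80pt,left=70pt,right=70pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\title[A cohomology free diffeomorphism of the torus]{A cohomology free diffeomorphism of the torus that is not a translation: the Greenfield-Wallach conjecture fails on a flat manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\intd}{\,{\rm d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\newtheorem{mainTheorem}{Theorem}
\renewcommand{\themainTheorem}{\Alph{mainTheorem}}
\newtheorem{mainCorollary}[mainTheorem]{Corollary}
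\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\begin{abstract}
On every torus of large even dimension we construct a smooth volume preserving diffeomorphism that is cohomology free and acts on homology by a matrix of order six. This disproves the Herman-Katok conjecture, already on tori. The suspension is a globally hypoelliptic vector field on a closed orientable flat manifold that is not a torus, so the Greenfield-Wallach conjecture is false. As a consequence, for every $k$ there is an $\R^{k}$-action with globally hypoelliptic orbitwise laplacian on a manifold that is not a nilmanifold.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected orientable manifold. A smooth vector field $X$ on $M$ is \textit{cohomology free} if the equation
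\begin{align}
Xu=\varphi-c,\qquad u\in C^{\infty}(M),\ c\in\CC,
\end{align}
can be solved for each $\varphi\in C^{\infty}(M)$. For a diffeomorphism $f$ one asks the same of the equation $u\circ f-u=\varphi-c$. A vector field is \textit{globally hypoelliptic} (GH) if every distribution whose derivative along $X$ is a smooth top form is itself a smooth top form. A vector field is GH exactly when it is cohomology free \cite{ChenChi,Forni}. Fourier series show that diophantine linear flows and diophantine translations on tori are cohomology free. In 1973 S. Greenfield and N. Wallach \cite{GW} conjectured that, up to smooth conjugacy, there are no other GH vector fields. The corresponding conjecture for cohomology free systems goes back to M. Herman \cite[Probl\`eme 2]{Herman} and A. Katok \cite{Hurder,Katok}.

The conjectures have been confirmed in many cases. F. and J. Rodriguez Hertz \cite{RH} showed that a cohomology free flow fibers over a linear flow on $\T^{b_{1}(M)}$. G. Forni \cite{Forni} and A. Kocsard \cite{Kocsard} settled the case of flows in dimension $3$, and L. Flaminio, G. Forni and F. Rodriguez Hertz \cite{FFRH} that of homogeneous flows. R. Luz and N. dos Santos \cite{LuzSantos} treated diffeomorphisms of $\T^{d}$ when $d\leq3$, and for all $d$ when the diffeomorphism is homotopic to the identity. In the other direction, A. Avila, B. Fayad and A. Kocsard \cite{AFK} found diffeomorphisms of manifolds other than tori whose coboundaries are dense among functions of mean zero. However, N. Karaliolios \cite{Karaliolios} showed that the usual Anosov-Katok schemes do not give cohomology free examples.

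Our starting point is the work of S. Sandfeldt \cite{Sandfeldt}, who proved the Greenfield-Wallach conjecture for all vector fields on all nilmanifolds. He points out that for diffeomorphisms the problem is open even on $\T^{d}$, because it is not known whether a cohomology free diffeomorphism has to be homotopic to the identity. We show that it does not.

\begin{mainTheorem}\label{ThmA}
For every even $d\geq20000$ there is a cohomology free $C^{\infty}$ diffeomorphism $f$ of $\T^{d}$ that preserves Lebesgue measure and acts on $H_{1}(\T^{d},\Z)$ by a matrix of order six. In particular, $f$ is not topologically conjugate to a translation.
\end{mainTheorem}

The map $f$ is a return map of the flow in the next theorem. This theorem shows that the result of \cite{Sandfeldt} does not extend from nilmanifolds to their finite quotients.

\begin{mainTheorem}\label{ThmB}
The Greenfield-Wallach conjecture is false. For every even $d\geq20000$ there is a closed orientable flat manifold $M$ of dimension $d+1$, with holonomy group $\Z/6\Z$, that carries a $C^{\infty}$ cohomology free, and hence globally hypoelliptic, vector field.
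\end{mainTheorem}

An $\R^{k}$-action with generators $X_{1},\dots,X_{k}$ is called GH if its orbitwise laplacian $-(X_{1}^{2}+\dots+X_{k}^{2})$ is globally hypoelliptic. In \cite[Remark 2]{Sandfeldt} it is asked whether all such actions are translation actions on nilmanifolds. The answer is negative in every rank.

\begin{mainCorollary}\label{CorC}
For every $k\geq1$ there is a locally free {\rm GH} action of $\R^{k}$ on a closed manifold whose fundamental group is not nilpotent.
\end{mainCorollary}

\begin{remark}
The map $f^{6}$ is not cohomology free. Otherwise it would be conjugate to a minimal translation by \cite{LuzSantos}, and $f$, which commutes with it, would be conjugate to a translation. The preprint \cite{Santos} announces the opposite of Theorem \ref{ThmA}. It relies on the assertion that powers of a cohomology free diffeomorphism are cohomology free (Proposition 3 there). No complete proof of that assertion is given there, and $f$ is a counterexample to it.
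\end{remark}

\begin{remark}
We have not tried to make the dimension small. The proof says nothing about flows in dimension $4$ or about real analytic systems.
\end{remark}

We now describe the proof. We build vector fields $X_{n}$ on a torus, all invariant under an affine map $g$ of order six. Each is a skew product over a linear flow and moves the fiber by a finite list of shears, called \textit{gates}. After a rescaling of time and a change of coordinates of polynomial size in a large parameter $T_{n}$, the field $X_{n}$ becomes $X_{n+1}$ up to an error $O(T_{n}^{-\infty})$. These errors are summable in the original coordinates, and our vector field is $X_{0}$ corrected by their sum.

Most gates of $X_{n}$ serve to translate the fiber coordinates by \textit{masks}, which are equidistributed functions of fast base variables. Masks make ergodic averages vanish to infinite order. They must not do this to everything, because the gates of $X_{n+1}$ have to arise as ergodic sums of the remaining gates of $X_{n}$, the \textit{readers}. We therefore leave a small defect in the equidistribution. After a few renormalizations a function can detect this defect only if it transforms by a non-trivial character under $g^{2}$ or $g^{3}$. The coefficients of an invariant vector field can do so, but an invariant function cannot.

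The passage to the limit is in the spirit of \cite{AK}. The idea of obtaining a prescribed map as a renormalization, by placing its factors one after another along a slow orbit, appears in \cite{BGH}. The use of independent masks against observers who see few variables is borrowed from cryptography \cite{ISW}, and the language of moderate and negligible sequences from \cite{Colombeau}.

\section{Background and definitions}

We write $\T=\R/\Z$ and $\e(t)=e^{2\pi it}$. The $C^{s}$-norm is denoted by $\norm{\cdot}_{s}$.

\subsection{The manifold}

Let $\zeta=\e(1/3)$ and $E=\CC/\Z[\zeta]$. We use coordinates $z=z^{1}+z^{2}\zeta$ on $E$, with $z^{1},z^{2}\in\T$. The characters of $E$ are $\e(\ell(z))$, where $\ell$ runs through the lattice $E^{*}$ of real linear forms on $\CC$ that are integral on $\Z[\zeta]$.

A \textit{register} is an element of $\{2,3\}\times\Z/2\Z\times\{0,1\}$. Its first entry is its \textit{order} and its second entry is its \textit{parity}. Two registers are \textit{opposite} if their orders differ. For a register $k$ put $\rho_{k}=-1$ if the order is $2$, and $\rho_{k}=\zeta$ if the order is $3$. The construction has levels $n=0,1,2,\dots$. A register is \textit{open} at level $n$ if its parity is $n$ mod $2$, and \textit{hidden} otherwise. So the open registers of level $n$ are the hidden registers of level $n+1$.

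Write $d=2N+16$, so that $N\geq9992$. Let $\widetilde{M}=\T^{2N+1}\times E^{8}$. The fiber coordinates $y=(y_{k})$ are indexed by the registers, and the base coordinates are
\begin{align*}
\xi=(t,p,q)=(p_{0},p_{1},\dots,p_{N},q_{1},\dots,q_{N}),\qquad t=p_{0},\quad x:=p_{N}.
\end{align*}
Define
\begin{align*}
g(\xi,y)=\left(\xi+(\tfrac16,\dots,\tfrac16),(\rho_{k}y_{k})_{k}\right),\qquad M=\widetilde{M}/\langle g\rangle.
\end{align*}
The map $g$ generates a free action of $\Z/6\Z$ by orientation preserving isometries. Thus $M$ is an orientable flat manifold with holonomy $\Z/6\Z$. From now on \textit{invariant} means $g$-invariant. We put $\Sigma=\{\xi:t\in\frac16\Z/\Z\}$.

\subsection{Moderate and negligible sequences}

We will use three large constants $A$, $B$, $T_{0}$, chosen in this order after $N$ and all cutoff functions have been fixed. The integer $B$ is odd and $T_{0}\equiv2$ mod $6$. Put $T_{n+1}=T_{n}^{B}$, so that $T_{n}\equiv2$ mod $6$ for all $n$.

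\begin{definition}
A sequence $(\varphi_{n})$ of smooth functions or vector fields has \emph{growth at most $c$} if there are constants $C$ and $C_{s}$ with $\norm{\varphi_{n}}_{s}\leq C_{s}T_{n}^{C+cs}$ for all $s$ and $n$. It is \emph{moderate} if this holds for some $c$. It is \emph{subpolynomial} if $\norm{\varphi_{n}}_{s}=O(T_{n}^{c})$ for all $s$ and all $c>0$, and \emph{negligible} if this holds for all $s$ and all $c<0$.
\end{definition}

The last three notions are unaffected by shifting the index $n$. By interpolation, a moderate sequence is negligible as soon as its $C^{0}$-norms, or its $L^{2}$-norms, are $O(T_{n}^{c})$ for all $c<0$. We often drop $n$ from the notation.

\subsection{Renormalization of the base}

At level $n$ put $a_{j}=T_{n}$ for $1\leq j<N$, and $a_{N}=T_{n}^{3}$. Define $L_{n}\in{\rm GL}(2N+1,\Z)$ by $L_{n}\xi=(t',p',q')$, where
\begin{align}
t'=x,\qquad p_{j}'=q_{j},\qquad q_{j}'=a_{j}p_{j}-p_{j-1}\qquad(1\leq j\leq N).
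\end{align}
Since $a_{j}\equiv2$ mod $6$, the map $L_{n}$ commutes with the action of $g$ on the base.

Given a vector $(1,\alpha,\alpha')\in\{1\}\times[0,1]^{N}\times[0,1]^{N}$, set $\varpi_{N}=1$, $\varpi_{j-1}=a_{j}\varpi_{j}-\alpha_{j}'$ and $\eps=1/\varpi_{0}$. Then $\omega=\eps(\varpi_{0},\dots,\varpi_{N},\alpha)$ lies in the same compact set, depends continuously on $(\alpha,\alpha')$, and satisfies $L_{n}\omega=\eps(1,\alpha,\alpha')$. By compactness we can fix a sequence $\omega_{n}$ in this set with
\begin{align}
L_{n}\omega_{n}=\eps_{n}\omega_{n+1}.
\end{align}
At level $n$ we write $\omega=\omega_{n}$ and $\omega_{n+1}=(1,\alpha,\alpha')$. We have $\varpi_{l}=T^{N+2-l}(1+O(1/T))$ for $l<N$. In particular $\eps$ is comparable to $T^{-N-2}$.

For $(p',q')\in\T^{2N}$ consider the line $\xi(\tau)=L_{n}^{-1}(0,p',q')+\tau\omega$. Along this line
\begin{align}\label{Eq:Line}
x=\eps\tau,\qquad q=p'+x\alpha,\qquad a_{j}p_{j}-p_{j-1}=q_{j}'+x\alpha_{j}'.
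\end{align}
Let $G$ be a smooth function on $\Sigma$, supported where $x$ lies in a compact interval $I\subset(-\frac12,\frac12)$. We allow $G$ to depend on a parameter in a torus. Its \textit{orbit sum} is
\begin{align*}
\cS G(p',q')=\sum_{\tau:\ \xi(\tau)\in\Sigma,\ \eps\tau\in I}G(\xi(\tau)).
\end{align*}
The sum has $O(1/\eps)$ terms, and the entries of $L_{n}^{-1}$ are $O(T^{N+2})$. So if $G$ has growth at most $c$, then $\cS G$ has growth at most $c+N+2$.

\begin{lemma}\label{L:Poisson}
Let $G$ be a moderate sequence of such functions.
\begin{enumerate}[label=(\roman*)]
\item Fix $1\leq j\leq N$. Suppose that every derivative of $G$ of order $s$ in $(p,q)$ is bounded by $C_{s}T^{C+s/8}a_{j}^{s'}$, where $s'$ counts the differentiations in $p_{j}$ and $x$. Then, up to negligible terms, $\cS G$ depends on $q'$ only through $q_{j}'$, and it does not change if $G$ is averaged over any of the variables $p_{l}$ with $1\leq l<N$, $l\neq j-1,j$.
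\item Suppose that these bounds hold without the factor $a_{j}^{s'}$. Let $\overline{G}(x,q)$ be the average of $G$ over $t,p_{1},\dots,p_{N-1}$. Then, up to a negligible term,
\begin{align*}
\cS G(p',q')=\frac{6}{\eps}\int_{I}\overline{G}(x,p'+x\alpha)\intd x.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to bound the errors in $C^{0}$. Expand $G$ in a Fourier series in all base variables except $x$, with frequencies $\mathbf{k}=(k_{0},\dots,k_{N-1},k_{q})$ and coefficients $G_{\mathbf{k}}(x)$. Here $k_{0}$ is defined mod $6$. With a negligible error we may keep only the terms with $|k_{q}|\leq T^{1/4}$ and $|k_{l}|\leq T^{1/4}$ for $1\leq l<N$, except that in (i) with $j<N$ we allow $|k_{j}|\leq T^{5/4}$. Poisson summation gives
\begin{align*}
\cS G=\frac{6}{\eps}\sum_{\mathbf{k}}\e(\mathbf{k}\cdot\xi(0))\int_{I}G_{\mathbf{k}}(x)\,\e\big(x(Z+k_{q}\cdot\alpha)\big)\intd x,\qquad Z=\sum_{l<N}k_{l}\varpi_{l},
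\end{align*}
where $k_{0}$ now runs through $\Z$. By integration by parts we may discard the terms with $|Z|>2Na_{j}T^{1/4}$ in (i), and those with $|Z|>2NT^{1/4}$ in (ii).

Consider a remaining term, and suppose that $l<N$ is the first index with $k_{l}\neq0$. Unless we are in case (i) and $l=j-1$, the later summands of $Z$ are $O(T^{-3/4}\varpi_{l})$, so $|Z|\geq\varpi_{l}/2$. This is at least $T^{3}/4$, and at least $T^{4}/4$ if $l\leq N-2$. Such a term has been discarded. In (ii) we conclude that $k_{0}=\dots=k_{N-1}=0$, which gives the formula.

In (i) we conclude that $k_{l}=0$ for $l<j-1$. Suppose $j<N$. Then $k_{j-1}=O(T^{1/4})$, by the truncation if $j>1$ and by the bound on $Z$ if $j=1$. Hence
\begin{align*}
Z=(Tk_{j-1}+k_{j})\varpi_{j}+\sum_{j<l<N}k_{l}\varpi_{l}+O(T^{1/4}).
\end{align*}
The same argument now shows that $Tk_{j-1}+k_{j}=0$ and that $k_{l}=0$ for $j<l<N$. So for every $j$ the remaining terms have $k_{l}=0$ for $l\neq j-1,j$, and $\e(\mathbf{k}\cdot\xi(0))=\e(k_{q}\cdot p'-k_{j-1}q_{j}')$. This proves (i).
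\end{proof}

\subsection{Equidistributed functions}

A function has \textit{scale} $\Lambda\geq1$ if $\norm{\varphi}_{s}\leq C(C\Lambda)^{s}s!^{2}$ for all $s$. For a family of functions we require $C$ to be uniform. A single function of scale $1$ is called \textit{Gevrey}. There are Gevrey cutoff functions, and the Gevrey class is closed under products, composition and the inverse function theorem (see \cite{Komatsu}). By rescaling, the composition of a fixed Gevrey function with maps whose derivatives of order $s\geq1$ are at most $(C\Lambda)^{s}s!^{2}$ has scale $\Lambda$. All cutoff functions below are Gevrey. The next lemma is proved in Appendix \ref{App}.

\begin{lemma}\label{L:Uniform}
There is a Gevrey function $h:\T^{3}\to\R$ such that $h$ mod $1$ sends Lebesgue measure to Lebesgue measure.
\end{lemma}

For $u=(u_{1},u_{2})\in\T^{3}\times\T^{3}$ put $\mathsf{h}(u)=h(u_{1})+h(u_{2})\zeta\in\CC$. Its image in $E$ is uniformly distributed. For $\ell\in E^{*}\setminus0$ let $\ell^{\vee}\in\CC$ be the shortest vector with $\ell(\ell^{\vee})=1$. For $|\delta|\leq1/2$ and $\phi\in\T$ let
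\begin{align*}
\Theta(w)=w+\frac{\delta}{2\pi}\sin\big(2\pi(\ell(w)-\phi)\big)\ell^{\vee}.
\end{align*}
This is a diffeomorphism of $\CC$ that commutes with lattice translations. Its Jacobian is $1+\delta\cos2\pi(\ell(w)-\phi)$. Its inverse is
\begin{align}\label{Eq:Kepler}
\Theta^{-1}(w)=w+\delta\,Q(\delta,\ell(w)-\phi)\,\ell^{\vee},
\end{align}
where $Q$ is one fixed real analytic function on $[-\frac12,\frac12]\times\T$.

Fix Gevrey functions $\mathsf{a},\mathsf{b}:\T\to\R$ of mean zero such that $\mathsf{b}=1$ wherever $\mathsf{a}\neq1$, and $\mathsf{b}=0$ on a set of measure at least $2/3$. For $(u,u',u'')\in\T^{6}\times\T^{6}\times\T$ and $z\in E$ define
\begin{align}
\mathsf{m}(u,u',u'',z;\delta,\ell,\phi)=\mathsf{a}(u''+z^{1})\,\Theta^{-1}(\mathsf{h}(u))+\mathsf{b}(u''+z^{1})\,\mathsf{h}(u').
\end{align}
When $\delta=0$ we omit $\ell$ and $\phi$.

\begin{lemma}\label{L:Law}
The function $\mathsf{m}$ has mean zero in $z^{1}$. There are numbers $c_{\ell}$ with $1/3\leq|c_{\ell}|\leq1$ such that, for every $z$,
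\begin{align*}
\int\e(\ell(\mathsf{m}))\intd u\intd u'\intd u''=\frac{c_{\ell}\delta}{2}\e(\phi),\qquad\int\e(\ell'(\mathsf{m}))\intd u\intd u'\intd u''=0\quad(\ell'\neq0,\pm\ell).
\end{align*}
In particular $\mathsf{m}$ is uniformly distributed in $E$ if $\delta=0$, or if we also average over $\phi$.
\end{lemma}

\begin{proof}
The first claim holds because $\mathsf{a}$ and $\mathsf{b}$ have mean zero. Fix $u''$. If $\mathsf{a}\neq1$, the second summand is uniformly distributed and independent of the first. If $\mathsf{a}=1$, the density in $E$ of the first summand is the Jacobian of $\Theta$. This gives the formulas with $c_{\ell}=\iint\e(\mathsf{b}(u'')\ell(\mathsf{h}(u')))\intd u'\intd u''$. The integrand has modulus $1$, and it equals $1$ on a set of measure at least $2/3$.
\end{proof}

\section{Construction of the vector fields}

\subsection{Gates}

A \textit{group} is a set of $14$ of the variables $p_{1},\dots,p_{N-1}$, written $U=(u,u',u'',\kappa)\in\T^{6}\times\T^{6}\times\T\times\T$. We reserve the following pairwise disjoint sets of variables.
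\begin{itemize}
\item For each ordered pair of opposite registers, seven \textit{background groups}.
\item For each register, three \textit{kits}. A kit consists of groups $U_{0},\dots,U_{18}$ and one more variable $\sigma$.
\end{itemize}
This uses $32\cdot7\cdot14+24\cdot(19\cdot14+1)=9544$ variables. In a kit, let $\kappa_{1},\dots,\kappa_{7}$ be the last variables of $U_{1},\dots,U_{7}$, and put $K=\kappa_{1}+\dots+\kappa_{7}$. The map $g$ adds $1/6$ to $K\in\T$.

\begin{definition}\label{Def:Type}
A \emph{type} $\gamma$ consists of opposite registers $i$ and $r$, a set $J\subset\{1,\dots,N\}$ with $|J|\leq18$, an index $1\leq j\leq N$, and a number $\lambda$ that is $0$ or a sixth root of unity. We require $j=N$ if $\lambda=0$. The set of types is the disjoint union of the following two families.
\begin{enumerate}[label=(\roman*)]
\item \emph{Reading types:} $\lambda=0$ and $p_{J}=(x,\sigma,\kappa_{1},\dots,\kappa_{7})$ for one of the kits of $r$.
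\item \emph{Masking types:} $p_{J}$ meets at most three groups.
\end{enumerate}
A \emph{gate} of type $\gamma$ is a smooth function $v:\T^{J}\times E\to\CC$ that has mean zero over $E$ for each $p_{J}$. If $\gamma$ is a reading type, $v$ must also be $\frac16$-periodic in $x$.
\end{definition}

When a type $\gamma$ is under discussion, $i,r,J,j,\lambda$ denote its data. We regard a gate as a function on $\Sigma\times E^{8}$. It equals $v(p_{J},y_{r}+q_{j}\lambda)$ at $t=0$, and it is extended by the rule $v\circ g=\rho_{i}v$.

Order the types so that the reading types come first. Divide $[0,\frac16]$ into consecutive intervals, one \textit{slot} for each type. In the interior of the slot of $\gamma$ choose closed intervals $I_{\gamma}^{1}\supset\dots\supset I_{\gamma}^{6}$, each in the interior of the previous one. For $1\leq l\leq5$ choose $0\leq\theta_{\gamma}^{l}\leq1$ supported in the interior of $I_{\gamma}^{l}$ and equal to $1$ near $I_{\gamma}^{l+1}$. Choose also two functions of integral $1$: a function $b_{\gamma}$ supported in $I_{\gamma}^{6}$, and a function $o_{\gamma}$ supported in the interior of the slot, to the left of $I_{\gamma}^{1}$. All these functions are extended with period $\frac16$. We take $T_{0}$ so large that every $\eps_{n}$ is much smaller than all margins in these choices.

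Let $\{t\}\in[0,\frac16)$ be the residue of $t$ mod $\frac16$. At level $n$ put $\pi\xi=\xi-\{t\}\omega_{n}\in\Sigma$. Given one gate $v_{n,\gamma}$ of each type, we define
\begin{align}\label{Eq:Xn}
X_{n}=\omega_{n}\cdot\partial_{\xi}+\sum_{\gamma}b_{\gamma}(t)\,v_{n,\gamma}(\pi\xi,y)\,\partial_{i(\gamma)}.
\end{align}
Here $v\partial_{i}$ is the real vector field with $\dot{y}_{i}=v$. The field $X_{n}$ is smooth, invariant and volume preserving. Between two visits to $\Sigma$ its flow performs the shears $y_{i}\mapsto y_{i}+v_{n,\gamma}$, one after another. It remains to choose the gates.

\subsection{Masks}\label{SubSec:Masks}

Fix a level $n$. A \textit{mask} with \textit{target} $k$ and \textit{source} $k'$ is a smooth function $\eta(\xi,y_{k'})\in\CC$, defined for $\xi\in\Sigma$, with $\eta\circ g=\rho_{k}\eta$. The source is always open and opposite to the target. Since $x$ is the time variable $t'$ of level $n+1$, we use the slots in the variable $x$ as well. There are three kinds of masks.

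\medskip
\noindent\textit{Background masks.} Let $k'$ be open and opposite to $k$. Each of the seven background groups of $(k,k')$ gives a mask, which at $t=0$ equals
\begin{align*}
\vartheta_{k,k'}(x)\,\mathsf{m}(u,u',u'',y_{k'};0).
\end{align*}
The weight $\vartheta_{k,k'}$ is $\frac16$-periodic. In the slot of $\gamma$ it is defined as follows. Start with $1$ if $k$ is hidden, with $\theta_{\gamma}^{2}$ if $k$ is open and $k\in\{i,r\}$, and with $0$ otherwise. Multiply by $1-\theta_{\gamma}^{1}$ if $k'\in\{i,r\}$. Multiply by $1-\theta_{\gamma}^{5}$ if $k=r$. Where its weight is $1$, a background mask is uniformly distributed as a function of its group, for every $t$.

\medskip
The other masks belong to a single type $\gamma$. Choose a kit $\cK(\gamma)$ of $r$ that contains neither $p_{j-1}$ nor $p_{j}$. Choose an open register $r^{*}\neq i$ opposite to $r$, and write $z=y_{r^{*}}$. The masks below have target $r$ and source $r^{*}$. We define them for $x\in[0,\frac16]$ and all $t\in\frac16\Z/\Z$, and extend them by the rule $\eta\circ g=\rho_{r}\eta$.

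\medskip
\noindent\textit{The twist.} Fix real Gevrey functions $\Psi$ and $W$ on $\T^{2}$, supported in $I_{\gamma}^{6}\times\T$, with
\begin{align*}
\int\Psi(p,z^{2})\intd z^{2}=0,\qquad\int W(p,z^{2})\intd p=1,\qquad\Psi(p,z^{2})=p\ \text{ on }\supp W.
\end{align*}
To get them, take two disjoint intervals in the interior of $I_{\gamma}^{6}$ and two proper arcs whose interiors cover $\T$. Using a partition of unity in $z^{2}$, choose $W$ supported in the two resulting rectangles. Near each interval let $\Psi$ be a cutoff of $p$, times a function of $z^{2}$ that has mean zero and equals $1$ on the corresponding arc. The twist is the mask
\begin{align}
a_{j}\,\theta_{\gamma}^{4}(x)\,\Psi(p_{j},z^{2})\,\lambda.
\end{align}
Put $\Omega=W(x,z^{2})W(p_{j},z^{2})$ if $j<N$, and $\Omega=W(x,z^{2})$ if $j=N$.

\medskip
\noindent\textit{Kit masks.} The possible frequencies of a gate of type $\gamma$ are the pairs $(m,\ell)\in\Z^{J}\times(E^{*}\setminus0)$, with $m_{N}\in6\Z$ if $\gamma$ is a reading type. List them by non-decreasing length as $(m_{\nu},\ell_{\nu})$, $\nu\geq1$. Then
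\begin{align}\label{Eq:Enumeration}
|(m_{\nu},\ell_{\nu})|\leq C\nu,\qquad\nu\leq C|(m_{\nu},\ell_{\nu})|^{20}.
\end{align}
Take a fixed non-zero bump function with values in $[0,1]$, and move it affinely into the interior of $[\frac{1}{6(\nu+1)},\frac{1}{6\nu}]$. Let $\beta_{\nu}$ be the $\frac16$-periodic extension. The $\beta_{\nu}$ have disjoint supports and scale $\nu^{2}$, and $\int\beta_{\nu}^{20}\geq\nu^{-2}/C$. Put
\begin{align}
\delta_{\nu}=\delta_{*}\exp\left(-A^{n+1/2}\log^{2}(3+\nu)\right),
\end{align}
where $\delta_{*}>0$ is fixed so that $\delta_{*}(1+|\Omega|)\leq1/2$.

Each group $U_{\iota}$ of $\cK(\gamma)$, $0\leq\iota\leq18$, gives a mask $\theta_{\gamma}^{4}(x)\,\mathsf{m}(u,u',u'',z;\delta,\ell,\phi)$. Its parameters are selected by the variable $\sigma$ of the kit. We take $\delta=0$ if $\sigma$ lies in no $\supp\beta_{\nu}$. If $\sigma\in\supp\beta_{\nu}$, we take $(m,\ell)=(m_{\nu},\ell_{\nu})$ and
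\begin{align}\label{Eq:Parameters}
\begin{aligned}
&\delta=\delta_{\nu}\beta_{\nu}(\sigma)\,\Omega,&&\phi=-\Big(\sum_{l\in J}m_{l}\Big)z^{2}-\ell(\lambda)p_{j-1}&&\text{for }\iota=0,\\
&\delta=\delta_{\nu}\beta_{\nu}(\sigma),&&\phi=m_{l(\iota)}\big(z^{2}+q_{l(\iota)}\big)+\kappa_{\iota}&&\text{for }\iota\geq1.
\end{aligned}
\end{align}
Here $l(1),l(2),\dots$ is a list of $J$. In the second line the first summand of $\phi$ is omitted if $\iota>|J|$, and $\kappa_{\iota}$ is omitted if $\iota>7$. The sum of the nineteen phases is
\begin{align}\label{Eq:SumOfPhases}
m\cdot q_{J}+K-\ell(\lambda)p_{j-1}.
\end{align}
By \eqref{Eq:Kepler} and \eqref{Eq:Enumeration}, a kit mask has the form
\begin{align}\label{Eq:Atoms}
(\text{a fixed Gevrey function})+\sum_{\nu}\delta_{\nu}\cdot(\text{a function of scale }\nu^{2}),
\end{align}
with constants independent of $n,A,B,T_{0}$. So all masks except the twists are bounded in each $C^{s}$, uniformly in $n$.

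\medskip
Let $\eta_{k}$ be the sum of all masks with target $k$. Each register is opposite to two open registers, and at most one of these lies in $\{i,r\}$. The following properties therefore hold for $x$ in the slot of $\gamma$.
\begin{enumerate}[label=(M\arabic*)]
\item Outside $I_{\gamma}^{2}$, all non-zero masks have hidden targets. Near $I_{\gamma}^{2}$, their targets are hidden or lie in $\{i,r\}$, and their sources do not lie in $\{i,r\}$. So locally in $x$ no register is both a source and a target.
\item Every hidden register other than $r$ has seven background masks of weight $1$. So does $i$ near $I_{\gamma}^{3}$. So does $r$ outside $\supp\theta_{\gamma}^{5}$, provided that $r$ is hidden or $x$ is near $I_{\gamma}^{3}$.
\item Twists and kit masks vanish outside $I_{\gamma}^{4}$. On $I_{\gamma}^{6}$ the background masks of $r$ vanish.
\end{enumerate}

The \textit{increment} of a mask is $\eta(\xi+\omega/6,y)-\eta(\xi,y)$. We claim that each increment is a sum of gates of masking type. Every mask has mean zero in its source. Among $p_{1},\dots,p_{N}$ it involves at most one group together with $x,\sigma,p_{j-1},p_{j}$. Only the kit masks with $1\leq\iota\leq|J|$ depend on $q$. For $x\in I_{\gamma}^{1}+l/6$, such a mask depends on $(z,q)$ only through $z+q_{l(\iota)}\rho_{r^{*}}^{l}\zeta$. We cut its increment at $t=0$ into the six pieces supported in these intervals, and each piece is a gate. Every other increment is a single gate. This proves the claim. We assign a masking type to each of these gates once and for all. For a masking type $\gamma'$ we define
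\begin{align}\label{Eq:MaskingGates}
v_{n,\gamma'}=\text{the sum of the increments and pieces of type }\gamma'.
\end{align}

\subsection{Readers}

The reading gates of level $n$ encode all the gates of level $n+1$. Let $v$ be a gate of any type $\gamma$, and let $\widehat{v}_{\nu}$ be its Fourier coefficient at $(m_{\nu},\ell_{\nu})$. Put
\begin{align*}
\mu_{\nu}=(c_{\ell_{\nu}}\delta_{\nu}/2)^{19},\qquad D_{\nu}=m_{\nu}\cdot\alpha_{J}+\ell_{\nu}(\lambda)\alpha_{j}',\qquad n_{r}=6/{\rm order}(r).
\end{align*}
With $\sigma$ and $K$ taken from $\cK(\gamma)$, define for $x\in[0,\frac16]$
\begin{align}\label{Eq:Reader}
\begin{aligned}
R^{0}(\sigma,K,x,y_{r})&=\theta_{\gamma}^{5}(x)\sum_{\nu}\frac{\eps\,\widehat{v}_{\nu}}{6n_{r}\mu_{\nu}\int\beta_{\nu}^{20}}\,\beta_{\nu}(\sigma)\,\e\big(\ell_{\nu}(y_{r})-K-D_{\nu}x\big),\\
R_{\gamma}[v]&=\sum_{l=0}^{5}\rho_{i}^{-l}R^{0}\big(\sigma,K+l/6,x,\rho_{r}^{l}y_{r}\big),
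\end{aligned}
\end{align}
and extend with period $\frac16$ in $x$. Then $R_{\gamma}[v]\circ g=\rho_{i}R_{\gamma}[v]$. If the series converges in $C^{\infty}$, then $R_{\gamma}[v]$ is a gate of the reading type $\gamma^{\circ}$ given by $i$, $r$ and $\cK(\gamma)$. For every reading type $\gamma'$ we want
\begin{align}\label{Eq:ReadingGates}
v_{n,\gamma'}=\sum_{\gamma:\ \gamma^{\circ}=\gamma'}R_{\gamma},\qquad R_{\gamma}:=R_{\gamma}[v_{n+1,\gamma}].
\end{align}

\begin{lemma}\label{L:Gates}
If $A$, $B$ and $T_{0}$ are large enough, there are gates $v_{n,\gamma}$ satisfying \eqref{Eq:MaskingGates} and \eqref{Eq:ReadingGates} for all $n\geq0$, such that the sequences $v_{n,\gamma}$ and $\eps^{-1}R_{\gamma}$ are subpolynomial.
\end{lemma}

\begin{proof}
In this proof $C$ does not depend on $n,A,B,T_{0}$. Write $\mathcal{L}(a)=\log^{2}(3+a)$. For functions on $\T^{J}\times E$ put
\begin{align*}
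\norm{v}_{(n)}=\sum_{\mathbf{k}}|\widehat{v}(\mathbf{k})|\exp\big(A^{n}\mathcal{L}(|\mathbf{k}|)\big).
\end{align*}
Then $\norm{v}_{s}\leq C_{s}\norm{v}_{(n)}$. A function of scale $\Lambda$ has $|\widehat{v}(\mathbf{k})|\leq C\exp(-C^{-1}(|\mathbf{k}|/\Lambda)^{1/2})$. Since $\mathcal{L}(|\mathbf{k}|)\leq2\mathcal{L}(\Lambda)+C(|\mathbf{k}|/\Lambda)^{1/4}$, such a function satisfies
\begin{align}\label{Eq:Scale}
\norm{v}_{(n)}\leq\exp\big(CA^{n}\mathcal{L}(\Lambda)+CA^{2n}\big).
\end{align}

We first bound the masking gates. For background masks use \eqref{Eq:Scale} with $\Lambda=1$. A twist is $a_{j}$ times a fixed Gevrey function of $(p_{j},x,z)$. The $p_{j}$- and $x$-components of $\omega$ are at most $2/a_{j}$, so the increment of a twist has scale $1$, uniformly in $n$. For kit masks we apply \eqref{Eq:Scale} to each term of \eqref{Eq:Atoms}. The sum $\sum_{\nu}\delta_{\nu}\exp(CA^{n}\mathcal{L}(\nu))$ is bounded once $A^{1/2}\geq C+1$. So for some constant $C_{1}$ all masking gates satisfy
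\begin{align*}
\norm{v_{n,\gamma'}}_{(n)}\leq\exp(C_{1}A^{2n}).
\end{align*}

Next, $|D_{\nu}|\leq C\nu$, so the $\nu$th term of \eqref{Eq:Reader} is $\eps\widehat{v}_{\nu}\nu^{2}\delta_{\nu}^{-19}$ times a function of scale $\nu^{2}$. By \eqref{Eq:Scale} and \eqref{Eq:Enumeration},
\begin{align*}
\norm{R_{\gamma}[v]}_{(n)}\leq\eps_{n}e^{CA^{2n}}\sum_{\nu}|\widehat{v}_{\nu}|\exp\big(CA^{n+1/2}\mathcal{L}(|(m_{\nu},\ell_{\nu})|)\big)\leq\eps_{n}e^{CA^{2n}}\norm{v}_{(n+1)},
\end{align*}
provided that $A^{1/2}\geq C$. Fix such an $A$, and take $B>A^{2}$.

Consider the Banach space of families of gates with norm $\sup_{n,\gamma}e^{-C_{1}A^{2n}}\norm{v_{n,\gamma}}_{(n)}$. The right sides of \eqref{Eq:MaskingGates} and \eqref{Eq:ReadingGates} define an affine map of this space. Since $\eps_{n}\leq T_{0}^{-B^{n}}$, this map is a contraction when $T_{0}$ is large. Its fixed point has the required bounds, because $e^{CA^{2n+2}}=T_{n}^{o(1)}$.
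\end{proof}

From now on $X_{n}$ is the vector field \eqref{Eq:Xn} with these gates.

\section{Renormalization}

\subsection{Orbit sums through the masks}

Fix a level and a type $\gamma$. Let $\sigma$ and $\kappa=(\kappa_{1},\dots,\kappa_{7})$ belong to $\cK(\gamma)$. Write $\mu_{\nu}^{+}=\mu_{\nu}$ and $\mu_{\nu}^{-}=\overline{\mu_{\nu}}$. The next formula will be used twice, first for readers and later for invariant functions.

\begin{lemma}\label{L:Leak}
Let $\psi(t,\sigma,\kappa,x,y_{r})$ have growth at most $1/10$, be supported in $x\in I_{\gamma}^{3}$, and have mean zero in $y_{r}$. Let $\widehat{\psi}(\ell)$ be its Fourier coefficients in $y_{r}$, and let $\langle\cdot\rangle$ be the average over $(t,\sigma,\kappa)$. For $w\in E^{8}$ put $z=w_{r^{*}}$ and $G=\psi(t,\sigma,\kappa,x,w_{r}+\eta_{r}(\xi,w))$. Then, up to a negligible term,
\begin{multline}\label{Eq:Leak}
\cS G=\frac{6}{\eps}\sum_{\nu,\pm}\mu_{\nu}^{\pm}\,\e\big(\pm(m_{\nu}\cdot p_{J}'+\ell_{\nu}(w_{r}+q_{j}'\lambda))\big)\\
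\times\int W(x,z^{2})\,\e(\pm D_{\nu}x)\,\big\langle\beta_{\nu}(\sigma)^{19}\e(\pm K)\widehat{\psi}(\pm\ell_{\nu})\big\rangle\intd x.
\end{multline}
\end{lemma}

\begin{proof}
The only mask that is not uniformly bounded in $C^{s}$ is the twist, so Lemma \ref{L:Poisson} (i) applies to $G$. We average $G$ over the variables $(u,u',u'')$ of all groups of $\cK(\gamma)$, and over one background group of $(r,r^{*})$ that contains neither $p_{j-1}$ nor $p_{j}$.

If $x\notin I_{\gamma}^{6}$ the result is zero. Indeed, either that background mask has weight $1$, or else $\theta_{\gamma}^{4}=1$ and the kit mask of $U_{0}$ is uniformly distributed because $\Omega=0$. If $x\in I_{\gamma}^{6}$, then $\eta_{r}$ is the sum of the twist and nineteen independent kit masks. On $\supp\Omega$ the twist equals $a_{j}p_{j}\lambda$. By Lemma \ref{L:Law} and \eqref{Eq:SumOfPhases}, the average is in both cases
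\begin{align*}
\sum_{\nu,\pm}\mu_{\nu}^{\pm}\beta_{\nu}(\sigma)^{19}\,\Omega\,\widehat{\psi}(\pm\ell_{\nu})\,\e\big(\pm(\ell_{\nu}(w_{r})+\ell_{\nu}(\lambda)(a_{j}p_{j}-p_{j-1})+m_{\nu}\cdot q_{J}+K)\big).
\end{align*}
By \eqref{Eq:Line}, the orbit sum does not change if we replace the expression in the inner parentheses by
\begin{align*}
m_{\nu}\cdot p_{J}'+\ell_{\nu}(w_{r}+q_{j}'\lambda)+D_{\nu}x+K.
\end{align*}
The resulting function of $(t,\sigma,\kappa,x,p_{j})$ satisfies the hypothesis of Lemma \ref{L:Poisson} (ii), uniformly in the parameters $(p',q',w)$. This holds because $\mu_{\nu}$ decays faster than every power of $\nu$, uniformly in $n$. If $j<N$, the variable $p_{j}$ occurs only in the factor $W(p_{j},z^{2})$, whose integral is $1$. This gives \eqref{Eq:Leak}.
\end{proof}

For $\xi\in\Sigma$ with $x$ in the slot of $\gamma$ put
\begin{align*}
F_{\gamma}(\xi,w)=R_{\gamma}\big(\sigma,K,x,w_{r}+\eta_{r}(\xi,w)\big),
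\end{align*}
and put $F_{\gamma}=0$ for other $x$. Let $\widetilde{v}_{n+1,\gamma}=\cS F_{\gamma}$. By (M1), these functions do not depend on $w_{i}$.

\begin{lemma}\label{L:Decode}
The difference $\widetilde{v}_{n+1,\gamma}(p',q',w)-v_{n+1,\gamma}(p_{J}',w_{r}+q_{j}'\lambda)$ is negligible.
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:Leak} to the restriction of $R_{\gamma}$ to the slot. This function depends on $\kappa$ through the factor $\e(-K)$, so only the sign $+$ contributes. On $\supp\beta_{\nu}$, the $l$th summand in \eqref{Eq:Reader} has frequency $\ell_{\nu}$ exactly when $\rho_{r}^{l}=1$. There are $n_{r}$ such $l$, and for each of them $\rho_{i}^{-l}\e(-l/6)=1$. Indeed, either $\rho_{i}=-1$ and $3\mid l$, or $\rho_{i}=\e(1/3)$ and $2\mid l$. Hence on $\supp W$
\begin{align*}
\big\langle\beta_{\nu}^{19}\e(K)\widehat{R}_{\gamma}(\ell_{\nu})\big\rangle=\frac{\eps\widehat{v}_{\nu}}{6\mu_{\nu}}\e(-D_{\nu}x).
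\end{align*}
Since $\int W\intd x=1$, the right side of \eqref{Eq:Leak} is the Fourier series of $v_{n+1,\gamma}$.
\end{proof}

\subsection{The conjugacies}

Regard $\widetilde{v}_{n+1,\gamma}$ as a function on $\{t'=0\}$, and extend it to $\Sigma\times E^{8}$ in the same way as a gate. Let $\widetilde{X}_{n+1}$ be given by \eqref{Eq:Xn} at level $n+1$, with these functions in place of the gates. By Lemma \ref{L:Decode}, $\widetilde{X}_{n+1}-X_{n+1}$ is negligible.

\begin{lemma}\label{L:Conjugacy}
There are volume preserving diffeomorphisms $\Phi_{n}$ of $\widetilde{M}$, covering $L_{n}^{-1}$ and commuting with $g$, such that
\begin{align*}
(\Phi_{n})_{*}(\eps_{n}\widetilde{X}_{n+1})=X_{n}.
\end{align*}
The derivatives of $\Phi_{n}^{\pm1}$ of order $s\geq1$ are bounded by $C_{s}T_{n}^{C_{0}s}$, where $C_{0}$ depends only on $N$.
\end{lemma}

\begin{proof}
Define $H(\xi,w)=(\xi,y)$ by
\begin{align}\label{Eq:H}
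y_{k}=w_{k}+\eta_{k}(\pi\xi,w)+\sum_{\gamma'\text{ masking},\ i(\gamma')=k}\Big(\int_{0}^{\{t\}}b_{\gamma'}\Big)v_{n,\gamma'}(\pi\xi,w).
\end{align}
By \eqref{Eq:MaskingGates}, the right side equals $w_{k}+\eta_{k}(\pi\xi+\omega/6,w)$ when $\{t\}$ is close to $\frac16$. So $H$ is smooth across $\Sigma$. By (M1), $H$ is locally a shear that translates the targets by functions of the sources. It is therefore a volume preserving diffeomorphism, and it commutes with $g$.

The derivative of \eqref{Eq:H} along $\omega$ is the masking part of $X_{n}$. On the support of $R_{\gamma}$ the register $i$ is not a source, so $H$ preserves $\partial_{i}$ there. The reading types come first, so the sum in \eqref{Eq:H} vanishes while the reading gates act. Hence, for $x$ in the slot of $\gamma$,
\begin{align*}
H^{*}X_{n}=\omega\cdot\partial_{\xi}+b_{\gamma^{\circ}}(t)F_{\gamma}(\pi\xi,w)\,\partial_{i}.
\end{align*}
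In the coordinates $\xi=L_{n}^{-1}\xi'$, and over the line \eqref{Eq:Line}, we have in the same slot
\begin{align*}
\eps\widetilde{X}_{n+1}=\omega\cdot\partial_{\xi}+\eps\,b_{\gamma}(x)\,\widetilde{v}_{n+1,\gamma}(p',q',w)\,\partial_{i}.
\end{align*}
The two coefficients of $\partial_{i}$ are independent of $w_{i}$ and supported in $x\in I_{\gamma}^{4}$. By the definition of $\widetilde{v}_{n+1,\gamma}$, they have the same integral along every line that crosses the slot. Let $P_{\gamma}(\xi,w)$ be the integral of the first minus the second, taken along the line from the beginning of the slot. Then $P_{\gamma}$ is supported in $x\in I_{\gamma}^{4}$, and the shear $w_{i}\mapsto w_{i}+P_{\gamma}$ sends the second field to the first.

Extend these shears by symmetry from $x\in[0,\frac16]$ to all $x$. Let $\Phi_{n}$ be the composition of $L_{n}^{-1}$, these shears and $H$. The masks are $O(T^{3})$ in each $C^{s}$ and the gates are subpolynomial. The entries of $L_{n}^{\pm1}$ and the lengths of the integrals are $O(T^{N+2})$. The derivative bounds follow from the chain rule.
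\end{proof}

We may assume $C_{0}\geq N+6$. Our last condition on $B$ is $B\geq100C_{0}$.

\subsection{The limit}

Put $\Xi_{n}=\Phi_{0}\circ\dots\circ\Phi_{n-1}$. Pull-back and push-forward by $\Xi_{n}$ act on $C^{s}$ functions and vector fields with norm at most
\begin{align}\label{Eq:Xi}
C_{s}^{n}(T_{0}\cdots T_{n-1})^{C_{0}(s+1)}\leq C_{s}'T_{n-1}^{3C_{0}(s+1)}.
\end{align}
So they preserve moderate sequences and negligible sequences. Let $Y_{n}=\eps_{0}\cdots\eps_{n-1}(\Xi_{n})_{*}X_{n}$. By Lemma \ref{L:Conjugacy},
\begin{align*}
Y_{n}-Y_{n+1}=\eps_{0}\cdots\eps_{n}(\Xi_{n+1})_{*}(\widetilde{X}_{n+1}-X_{n+1}),
\end{align*}
which is negligible. We have proved the following.

\begin{theorem}\label{Thm:Limit}
The fields $Y_{n}$ converge in $C^{\infty}$ to an invariant, volume preserving vector field $X$ that projects to $\omega_{0}\cdot\partial_{\xi}$. The sequence $X-Y_{n}$ is negligible.
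\end{theorem}

\section{The cohomological equation}

\subsection{Observables}

Let $(\varphi_{n})$ and $(\varphi_{n}')$ be moderate sequences of invariant functions on $\widetilde{M}$, defined for large $n$. We write $\varphi\approx\varphi'$ if $\varphi_{n}-\varphi_{n}'-X_{n}u_{n}$ is negligible for some moderate sequence of invariant functions $u_{n}$. Using $\widetilde{X}_{n}$ in place of $X_{n}$ gives the same relation. We call $\varphi$ \textit{trivial} if it is equivalent to a sequence of constants. By Lemma \ref{L:Conjugacy}, $(\varphi_{n})$ is trivial if the sequence whose term at level $n+1$ is $\varphi_{n}\circ\Phi_{n}$ is trivial.

\begin{definition}
Let $\psi$ be a sequence of invariant functions on $\Sigma\times E^{8}$ of growth at most $1/10$, and let $\gamma$ be a type. The \emph{observable} $[\gamma,\psi]$ is the sequence $o_{\gamma}(t)\psi(\pi\xi,y)$.
\end{definition}

So $[\gamma,\psi]$ evaluates $\psi$ just before the gate $\gamma$ acts. An invariant function on $\Sigma\times E^{8}$ is the same thing as an arbitrary function on the component $t=0$.

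Let $V_{\gamma}$ be the open interval between the supports of the two bumps $b_{\gamma'}$ that precede and follow $b_{\gamma}$. Suppose that $\varphi$ is moderate, invariant, and supported where $t$ lies in a fixed compact subset of $V_{\gamma}$ mod $\frac16$. Let $\psi(p,q,y)$ be the integral of $\varphi$ over the passage through $V_{\gamma}$ of one trajectory of $X_{n}$. This is the trajectory that lies over the line through $(0,p,q)$ and has fiber coordinate $y$ over $\supp o_{\gamma}$. Then
\begin{align}\label{Eq:Passage}
\varphi\approx o_{\gamma}(t)\psi(\pi\xi,y).
\end{align}
Indeed, the difference has integral zero over every such passage, so it has an invariant primitive supported in $V_{\gamma}$ mod $\frac16$. The primitive is moderate because the flow over $V_{\gamma}$ is a single explicit shear. The same holds if $\psi$ is computed with the trajectories of $\widetilde{X}_{n}$.

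\subsection{From one level to the next}

Fix an observable $[\gamma_{0},\psi]$. We cut it by a $\frac16$-periodic partition of unity in $x$. The \textit{inner window} of $\gamma$ is $\theta_{\gamma}^{3}$. The \textit{outer window} of $\gamma$ is the part of $1-\sum_{\gamma'}\theta_{\gamma'}^{3}$ that lies between $I_{\gamma}^{4}$ and the preceding interval $I_{\gamma'}^{4}$.

Let $\chi$ be one of the two windows of $\gamma$. Take the trajectory of $\widetilde{X}_{n+1}$ over the line through $(0,p',q')$ that has fiber coordinate $w$ over $\supp o_{\gamma}$. Its image under $\Phi_{n}$ is a trajectory of $X_{n}$. Let $\xi\in\Sigma$ be a point of the line \eqref{Eq:Line} with $x\in V_{\gamma}\cap\supp\chi$. By the proof of Lemma \ref{L:Conjugacy}, when the image next passes over $\supp o_{\gamma_{0}}$ its fiber coordinate is $y=y(\xi,w)$, where
\begin{align}\label{Eq:State}
y_{k}=w_{k}+\eta_{k}^{*}(\xi,w)\quad(k\neq i),\qquad y_{i}=w_{i}+\eta_{i}^{*}(\xi,w)+\sum_{l\geq l_{0}}F_{\gamma}(\xi-l\omega/6,w).
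\end{align}
The last sum runs over points in the current slot, with $l_{0}\in\{0,1\}$. It is absent for the outer window. The star means that each mask is evaluated at $\xi$ or at $\xi+\omega/6$, according to whether its increment has already been added. If $\gamma_{0}$ is a reading type, then $\eta^{*}=\eta$.

Put $G(\xi,w)=\chi(x)\psi(\xi,y(\xi,w))$ for $x\in V_{\gamma}$, and $G=0$ for other $x$. By \eqref{Eq:Passage} at level $n+1$,
\begin{align}\label{Eq:Transfer}
[\gamma_{0},\chi\psi]\circ\Phi_{n}\approx[\gamma,\eps\cS G].
\end{align}
The sum in \eqref{Eq:State} has $O(1/\eps)$ terms, and $\eps^{-1}R_{\gamma}$ is subpolynomial. So the derivatives of $y(\xi,w)$ in $(p,q)$ are at most $T^{o(1)}a_{j}^{s'}$, with $s'$ as in Lemma \ref{L:Poisson}. Hence $G$ satisfies the hypothesis of Lemma \ref{L:Poisson} (i). If the window is outer or $\lambda=0$, there is no twist and $G$ satisfies the hypothesis of (ii).

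Counting derivatives in $w$ as well, $G$ has growth at most $4$. So $\eps\cS G$ has growth at most $(N+6)/B\leq1/10$ at level $n+1$. Thus the right side of \eqref{Eq:Transfer} is again an observable. We call it a \textit{successor} of $[\gamma_{0},\psi]$, and we modify successors freely by negligible terms. An observable is trivial if all its successors are.

Lemma \ref{L:Poisson} gives the first of the following two properties. The second follows from \eqref{Eq:Parameters}, since $p'$ enters the line \eqref{Eq:Line} only through $q=p'+x\alpha$.
\begin{enumerate}[label=(S\arabic*)]
\item The successor depends on $q'$ only through $q_{j}'$. It is independent of $q'$ if the window is outer or $\lambda=0$.
\item The successor depends on $p_{l}'$ only if $\psi$ depends on $q_{l}$, or if the window is inner and $l\in J$. If $\gamma$ is a reading type and $\psi$ is independent of $q$, then the successor is $\frac16$-periodic in $p_{N}'$.
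\end{enumerate}

Call a group \textit{free} if $\psi$ does not depend on its variables and it contains neither $p_{j-1}$ nor $p_{j}$.

\begin{lemma}\label{L:Masking}
Suppose that at most six background groups are not free. Then the successor does not change if $\psi$ is replaced by its average over the following registers:
\begin{enumerate}[label=(\roman*)]
\item all hidden registers, for an outer window;
\item $i$ and all hidden registers other than $r$, for an inner window.
\end{enumerate}
In case (ii), if one of the groups $U_{1},\dots,U_{7}$ of $\cK(\gamma)$ is free, we may also average over $r$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:Poisson} it is enough to show that the replacement does not change the average of $G$ over all free groups. Fix $t$ and $x$. The variables of a free group enter $G$ only through the mask of that group, and possibly through the last sum in \eqref{Eq:State}. By (M2), each register listed in (i) or (ii) has a background mask of weight $1$ whose group is free. This mask is uniformly distributed, whether it is evaluated at $\xi$ or at $\xi+\omega/6$.

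In case (ii), average first over such a group for $i$. It does not occur in $F_{\gamma}$. So this replaces $\psi$ by its average over $y_{i}$, and the last sum in \eqref{Eq:State} disappears from $G$. After that, and in case (i) from the start, each free group affects just one register. We can then average over the listed registers one at a time.

For the last claim, note that near each $x\in I_{\gamma}^{3}$ either $\theta_{\gamma}^{5}=0$ or $\theta_{\gamma}^{4}=1$. In the first case we use a background mask of $r$. In the second we use the kit mask of the free group $U_{\iota}$. Its phase contains $\kappa_{\iota}$, so it is uniformly distributed by Lemma \ref{L:Law}.
\end{proof}

\subsection{Vanishing of observables}

\begin{theorem}\label{Thm:Trivial}
Every observable is trivial.
\end{theorem}

\begin{proof}
We treat larger and larger classes of observables $[\gamma_{0},\psi]$. Write $r_{0},J_{0},j_{0},\lambda_{0}$ for the data of $\gamma_{0}$. Call the observable \textit{$q$-local} if $\psi$ depends on $q$ only through $q_{j_{0}}$, and not at all when $\lambda_{0}=0$. Call it \textit{local} if, in addition, $\psi$ depends on $p$ only through $p_{J_{0}}$ and at most one more variable. Dependence on $t$ is always allowed.

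\medskip
\noindent\textit{Step 1: $\psi$ depends only on $t$, the hidden registers and at most one variable $p_{l}$.} At most three groups are not free. By Lemma \ref{L:Masking} we may replace $\psi$ by a function of $(t,p_{l})$. By Lemma \ref{L:Poisson} (ii), every successor then has the form $c_{n}o_{\gamma}(t)$ with constants $c_{n}$. This is equivalent to the constant $6c_{n}$.

\medskip
\noindent\textit{Step 2: the observable is local and $\gamma_{0}$ is a masking type.} At most $3+1+2=6$ groups are not free, so all parts of Lemma \ref{L:Masking} apply. After averaging, $G$ involves no twist and no kit mask. It depends on $w$ only through open registers, and on $q$ only through $q_{j_{0}}$. By Lemma \ref{L:Poisson} (ii), each successor depends only on these registers and on $p_{j_{0}}'$. These registers are hidden at level $n+1$, so Step 1 applies.

\medskip
\noindent\textit{Step 3: $\gamma_{0}$ is a reading type, $\psi$ depends only on $t$, $p_{J_{0}}$, $y_{r_{0}}$ and the hidden registers, and $\psi$ is $\frac16$-periodic in $x$.} At most two background groups are not free. Suppose that the window is outer, or that $\cK(\gamma)$ is not the kit that appears in $J_{0}$. In the second case all groups of $\cK(\gamma)$ are free. In both cases the argument of Step 2 shows that the successor is covered by Step 1.

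Now suppose that the window is inner and that the two kits agree, so that $r=r_{0}$. By Lemma \ref{L:Masking} we may assume $\psi=\psi(t,\sigma,\kappa,x,y_{r})$. This function is still invariant and $\frac16$-periodic in $x$. Its mean over $y_{r}$ contributes a constant to the successor, so assume that this mean is zero. Since $\eta^{*}=\eta$, the orbit sum $\cS G$ is given by \eqref{Eq:Leak} for $\chi\psi$.

Let $l\in\{2,3\}$ be the order of $r$. The map $g^{l}$ fixes $y_{r}$. By invariance and periodicity in $x$, the function $\psi$ is therefore unchanged when $l/6$ is added to each of $t,\sigma,\kappa_{1},\dots,\kappa_{7}$ while $x$ and $y_{r}$ are kept fixed. This translation preserves $\beta_{\nu}(\sigma)$, and it multiplies $\e(\pm K)$ by $\e(\pm l/6)\neq1$. Hence
\begin{align*}
\big\langle\beta_{\nu}(\sigma)^{19}\e(\pm K)\widehat{\psi}(\pm\ell_{\nu})\big\rangle=0
\end{align*}
for all $\nu$ and $x$. So the successor is negligible.

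\medskip
\noindent\textit{Step 4: the observable is local and $\gamma_{0}$ is a reading type.} Here $\psi$ is independent of $q$, and at most three background groups are not free. For an outer window, Lemma \ref{L:Masking} (i) shows that the successor is covered by Step 1. For the inner window of a masking type, the successor is local by (S1) and (S2), so Step 2 applies.

For the inner window of a reading type, Lemma \ref{L:Masking} (ii) shows that the successor depends on $w$ only through $w_{r}$ and the open registers. By (S1) and (S2) it depends on the base only through $p_{J}'$, and it is $\frac16$-periodic in $p_{N}'$. So Step 3 applies.

\medskip
\noindent\textit{Step 5: the general case.} By Steps 2 and 4, local observables are trivial. By (S1) and (S2), the successors of a $q$-local observable are local. By (S1), the successors of any observable are $q$-local.
\end{proof}

\subsection{Proof of Theorems \ref{ThmA} and \ref{ThmB}}

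We regard the vector field $X$ of Theorem \ref{Thm:Limit} as a vector field on $M$.

\begin{lemma}\label{L:Approximate}
For every moderate sequence $\varphi_{n}\in C^{\infty}(M)$ of functions of mean zero there is a moderate sequence $u_{n}\in C^{\infty}(M)$ such that $\varphi_{n}-Xu_{n}$ is negligible.
\end{lemma}

\begin{proof}
Let $(\varphi_{n})$ have growth at most $c$. By \eqref{Eq:Xi}, the sequence $\varphi_{n-l}\circ\Xi_{n}$ has growth at most $3C_{0}/B+c/B^{l}$. Fix $l$ so that this is at most $1/20$. Cut the sequence by a partition of unity in $t$ subordinate to the intervals $V_{\gamma}$, and apply \eqref{Eq:Passage} to each piece. The gates are subpolynomial, so the resulting functions $\psi$ have growth at most $1/10$. By Theorem \ref{Thm:Trivial} the sequence is trivial.

Pushing forward by $\Xi_{n}$, we get constants $c_{n}$ and a moderate sequence $u_{n}$ such that $\varphi_{n-l}-c_{n}-Y_{n}u_{n}$ is negligible. By Theorem \ref{Thm:Limit} we may replace $Y_{n}$ by $X$. Integration over $M$ shows that $c_{n}$ is negligible. It remains to shift the index by $l$.
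\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Let $\varphi\in C^{\infty}(M)$ have mean zero. Lemma \ref{L:Approximate} gives a moderate sequence $u_{n}$, which we may take of mean zero, such that $\varphi-Xu_{n}$ is negligible. The sequence $d_{n}=u_{n+1}-u_{n}$ is moderate and $Xd_{n}$ is negligible. Apply the lemma again to write $d_{n}=Xu_{n}'+e_{n}$, with $u_{n}'$ moderate and $e_{n}$ negligible. Since $X$ preserves volume,
\begin{align*}
\norm{d_{n}}_{L^{2}}^{2}=-\langle Xd_{n},u_{n}'\rangle_{L^{2}}+\langle d_{n},e_{n}\rangle_{L^{2}}.
\end{align*}
The right side is negligible, so $d_{n}$ is negligible by interpolation. Hence $u_{n}$ converges in $C^{\infty}(M)$, and the limit solves $Xu=\varphi$. So $X$ is cohomology free.

For global hypoellipticity, identify top forms with functions by means of the invariant volume. If $D$ is a distribution and $XD$ is smooth, then $XD$ has mean zero, so $XD=Xu$ with $u$ smooth. Then $D-u$ vanishes on the image of $X$, which consists of all functions of mean zero. Thus $D-u$ is constant and $D$ is smooth.

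Finally, $\pi_{1}(M)$ is not abelian, since $g$ acts non-trivially on $\pi_{1}(\widetilde{M})$. So $M$ is not a torus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $\phi^{\tau}$ be the flow of $X$. The torus $\{t=0\}\cong\T^{d}$ is a global section in $M$ with return time $\frac16$. The return map is $f=g^{-1}\circ\phi^{1/6}$. It preserves Lebesgue measure, and it acts on homology as the linear part of $g^{-1}$, which has order six.

Given $\psi\in C^{\infty}(\T^{d})$, define $\varphi\in C^{\infty}(M)$ by $\varphi(\phi^{\tau}z)=b(\tau)\psi(z)$ for $0\leq\tau\leq\frac16$, where $b$ has integral $1$ and compact support in $(0,\frac16)$. Solve $Xu=\varphi-c$ and integrate along the flow. On the section this gives $u\circ f-u=\psi-c/6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
Let $\R^{k}$ act on $M\times\T^{k-1}$ by the flow of $X$ and by translations. The action is locally free. The fundamental group is torsion free, virtually abelian and not abelian, so it is not nilpotent. The orbitwise laplacian is formally self-adjoint. As in the proof of Theorem \ref{ThmB}, it is therefore enough to show that its image contains every smooth function $\varphi$ of mean zero.

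We have $\Xi_{n}^{*}X=\eps_{0}\cdots\eps_{n-1}X_{n}$ up to a negligible term, and the $C^{1}$-norm of this field tends to $0$. Given $s$, apply Gronwall's inequality in these coordinates for one large $n$. This shows that composition with $\phi^{\tau}$ has norm at most $C_{s}e^{|\tau|}$ on $C^{s}(M)$.

Let $\varphi_{m}\in C^{\infty}(M)$, $m\in\Z^{k-1}$, be the Fourier coefficients of $\varphi$. For $m\neq0$ the function
\begin{align*}
u_{m}=\frac{1}{4\pi|m|}\int_{\R}e^{-2\pi|m||\tau|}\,\varphi_{m}\circ\phi^{\tau}\intd\tau
\end{align*}
solves $(4\pi^{2}|m|^{2}-X^{2})u_{m}=\varphi_{m}$, and $\norm{u_{m}}_{s}\leq C_{s}\norm{\varphi_{m}}_{s}$. The equation $-X^{2}u_{0}=\varphi_{0}$ is solved by applying Theorem \ref{ThmB} twice. The $u_{m}$ are the Fourier coefficients of a smooth solution.
\end{proof}

\appendix

\section{Proof of Lemma \ref{L:Uniform}}\label{App}

A real function on a torus has critical points, and these create singularities in its distribution. In dimension $3$ the singularities can be made to cancel.

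\begin{proof}[Proof of Lemma \ref{L:Uniform}]
Let $h_{0}(u)=\sum_{l=1}^{3}\cos2\pi u_{l}$. Near a critical point $u^{*}$ use the analytic coordinates $s_{l}=\sqrt{2}\sin\pi(u_{l}-u_{l}^{*})$. In these coordinates $h_{0}$ is an integer plus a quadratic form. After reordering the coordinates, each of the forms $\pm|s|^{2}$ occurs once, and each of the forms $\pm(s_{1}^{2}+s_{2}^{2}-s_{3}^{2})$ occurs three times.

Let $\chi\geq0$ be a Gevrey function that equals $1$ on $(-\infty,c]$ and $0$ on $[2c,\infty)$, with $c>0$ small. Near the two extrema take the measure $3\chi(|s|^{2})\intd s$. Near the six saddles take $\chi(s_{1}^{2}+s_{2}^{2})\chi(s_{3}^{2})\intd s$. Add a non-negative Gevrey density that vanishes near the critical points, so that the total measure $\varrho$ has a positive density. Let $P$ be the density of the image of $\varrho$ under $h_{0}$ mod $1$. We claim that $P$ is Gevrey.

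The image of a compactly supported Gevrey density under an analytic submersion is Gevrey. So we only need to examine the eight local measures near the value $\tau=0$ of the quadratic forms. Write $\tau_{+}=\max(\tau,0)$. The two extrema contribute
\begin{align*}
6\pi\tau_{+}^{1/2}+6\pi(-\tau)_{+}^{1/2}.
\end{align*}
For small $\tau$, a saddle with the form $s_{1}^{2}+s_{2}^{2}-s_{3}^{2}$ contributes
\begin{align*}
\pi\int_{s_{3}^{2}\geq-\tau}\chi(\tau+s_{3}^{2})\chi(s_{3}^{2})\intd s_{3}=\pi\int_{\R}\chi(\tau+s_{3}^{2})\chi(s_{3}^{2})\intd s_{3}-2\pi(-\tau)_{+}^{1/2}.
\end{align*}
The last integral is Gevrey in $\tau$. For the opposite form, replace $\tau$ by $-\tau$. There are three saddles of each sign, so the square roots cancel. This proves the claim. Moreover $P>0$, because every fiber of $h_{0}$ mod $1$ contains a regular point.

Normalize $\varrho$ to have mass $1$, and put $h_{1}(u)=\int_{0}^{h_{0}(u)}P(\tau)\intd\tau$. Then $h_{1}$ mod $1$ sends $\varrho$ to Lebesgue measure. Let $S:\T^{3}\to\T^{3}$ be the map whose $l$th component is the conditional distribution function, with respect to $\varrho$, of $u_{l}$ given $u_{1},\dots,u_{l-1}$. This is a Gevrey diffeomorphism that sends $\varrho$ to Lebesgue measure. The function $h=h_{1}\circ S^{-1}$ has the required property.
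\end{proof}

\begin{thebibliography}{99}

\bibitem{AK}
D.~V. Anosov and A.~B. Katok.
\newblock New examples in smooth ergodic theory. Ergodic diffeomorphisms.
\newblock {\em Trans. Moscow Math. Soc.}, 23:1--35, 1970.

\bibitem{AFK}
A.~Avila, B.~Fayad, and A.~Kocsard.
\newblock On manifolds supporting distributionally uniquely ergodic diffeomorphisms.
\newblock {\em J. Differential Geom.}, 99:191--213, 2015.

\bibitem{BGH}
P.~Berger, N.~Gourmelon, and M.~Helfter.
\newblock Every diffeomorphism is a total renormalization of a close to identity map.
\newblock {\em arXiv:2210.09064}, 2022.

\bibitem{ChenChi}
W.~Chen and M.~Y. Chi.
\newblock Hypoelliptic vector fields and almost periodic motions on the torus $\T^{n}$.
\newblock {\em Comm. Partial Differential Equations}, 25:337--354, 2000.

\bibitem{Colombeau}
J.~F. Colombeau.
\newblock {\em New Generalized Functions and Multiplication of Distributions}.
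\newblock North-Holland, 1984.

\bibitem{FFRH}
L.~Flaminio, G.~Forni, and F.~Rodriguez Hertz.
\newblock Invariant distributions for homogeneous flows and affine transformations.
\newblock {\em J. Mod. Dyn.}, 10:33--79, 2016.

\bibitem{Forni}
G.~Forni.
\newblock On the Greenfield-Wallach and Katok conjectures in dimension three.
\newblock {\em Contemp. Math.}, 469:197--213, 2008.

\bibitem{GW}
S.~J. Greenfield and N.~R. Wallach.
\newblock Globally hypoelliptic vector fields.
\newblock {\em Topology}, 12:247--254, 1973.

\bibitem{Herman}
M.~R. Herman.
\newblock R\'esultats r\'ecents sur la conjugaison diff\'erentiable.
\newblock In {\em Proceedings of the International Congress of Mathematicians (Helsinki, 1978)}, pages 811--820, 1980.

\bibitem{Hurder}
S.~Hurder.
\newblock Problems on rigidity of group actions and cocycles.
\newblock {\em Ergodic Theory Dynam. Systems}, 5:473--484, 1985.

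\bibitem{ISW}
Y.~Ishai, A.~Sahai, and D.~Wagner.
\newblock Private circuits: securing hardware against probing attacks.
\newblock In {\em CRYPTO 2003}, Lecture Notes in Comput. Sci. 2729, pages 463--481. Springer, 2003.

\bibitem{Karaliolios}
N.~Karaliolios.
\newblock Cohomological rigidity and the Anosov-Katok construction.
\newblock {\em arXiv:1711.02732}, 2017.

\bibitem{Katok}
A.~Katok.
\newblock {\em Combinatorial Constructions in Ergodic Theory and Dynamics}.
\newblock American Mathematical Society, 2003.

\bibitem{Kocsard}
A.~Kocsard.
\newblock Cohomologically rigid vector fields: the Katok conjecture in dimension 3.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:1165--1182, 2009.

\bibitem{Komatsu}
H.~Komatsu.
\newblock The implicit function theorem for ultradifferentiable mappings.
\newblock {\em Proc. Japan Acad. Ser. A}, 55:69--72, 1979.

\bibitem{LuzSantos}
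R.~U. Luz and N.~M. dos Santos.
\newblock Cohomology-free diffeomorphisms of low-dimension tori.
\newblock {\em Ergodic Theory Dynam. Systems}, 18:985--1006, 1998.

\bibitem{RH}
F.~Rodriguez Hertz and J.~Rodriguez Hertz.
\newblock Cohomology free systems and the first Betti number.
\newblock {\em Discrete Contin. Dyn. Syst.}, 15:193--196, 2006.

\bibitem{Sandfeldt}
S.~Sandfeldt.
\newblock Classification of abelian actions with globally hypoelliptic orbitwise laplacian I: The Greenfield-Wallach conjecture on nilmanifolds.
\newblock {\em arXiv:2409.15646}, 2024.

\bibitem{Santos}
N.~M. dos Santos.
\newblock Cohomology-free diffeomorphisms on tori.
\newblock {\em arXiv:1403.2074}, 2014.

\end{thebibliography}

\end{document}
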